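# Blow-up up to the critical line for the 2D fractional Boussinesq equations with smooth forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Boussinesq equations on $\mathbb R^2$ with viscosity $\Lambda^\alpha$ and thermal diffusion $\Lambda^\beta$. For all $0\le\beta<\alpha$ with $\alpha+\beta<1$, we construct a solution that blows up in finite time. Its initial data are smooth and compactly supported, and its forces are smooth in space and time through the singular time. For $\alpha\ge1/2$ this covers the entire supercritical range. For $\sqrt3-1<\alpha<1$ we obtain the exact threshold: global regularity for all smooth data and forces holds if and only if $\alpha+\beta\ge1$.

## 1. Introduction

For $z=(x,y)\in\mathbb R^2$, $\Lambda=(-\Delta)^{1/2}$ and $\kappa\ge0$, we study
$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\Lambda^\alpha u+\nabla p=\theta e_2+f,\qquad \nabla\cdot u=0,\\
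&\partial_t\theta+u\cdot\nabla\theta+\kappa\Lambda^\beta\theta=g.
\end{aligned}\tag{1.1}
$$
The central question is how much dissipation prevents singularities. Following Jiu, Miao, Wu and Zhang [12], the line $\alpha+\beta=1$ is called critical.

### Previous results

For $f=g=0$ and $\kappa>0$, global regularity is known in the following cases.

- **The endpoints** $(\alpha,\beta)=(1,0)$ and $(0,1)$ are due to Hmidi, Keraani and Rousset [10, 11].
- **Above the line**, Ye [18] treated $\alpha>(10-2\sqrt{10})/5\approx0.7351$, with an upper bound on $\beta$. Stefanov, Wu, Xu and Ye treated all $\alpha>2/3$ [15] and part of the range $\alpha\le2/3$ [16]. See also [5].
- **On the line**, the condition $\alpha>0.9132$ of [12] was relaxed to $\alpha>10/13$ in [17]. Li, Wu, Xu and Ye [13] recently reached $\alpha>(\sqrt{57}-5)/4\approx0.637$. See also [9].

The problem below the line is described in [16] as "largely out of reach". Singularities are known for the inviscid system. Chen and Hou [3] obtained them in the presence of a boundary. Córdoba, Laín-Sanclemente and Martínez-Zoroa [6] used forces of finite regularity, and Alpöge and Buckmaster [1] used smooth forces. To my knowledge, no blow-up from smooth finite-energy data and smooth forces was known for (1.1) with any $\alpha>0$. In particular, it was not known whether the critical line is a true threshold or a limitation of the methods.

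### New results

Write $H^\infty=\bigcap_l H^l(\mathbb R^2)$.

**Theorem 1.** *Let $0\le\beta<\alpha$, $\alpha+\beta<1$, $\kappa\ge0$ and $0<h_0<1-\alpha-\beta$. There exist $T>0$, forces $f,g\in C^\infty([0,T];H^\infty)$ vanishing to infinite order at $t=T$, and a solution $(u,\theta)\in C^\infty([0,T);H^\infty)$ of (1.1), with $u(0)=0$ and $\theta(0)\in C_c^\infty$, such that*
$$
\sup_{t<T}\|\theta(t)\|_{C^{h_0}}<\infty,\qquad \limsup_{t\uparrow T}\|\nabla\theta(t)\|_{L^\infty}=\infty .
$$
*The example can be chosen with forces arbitrarily small in any prescribed norm $C^l([0,T];H^l)$.*

For $\alpha\ge1/2$ the condition $\beta<\alpha$ is automatic. Taking $\kappa=0$ gives blow-up without thermal diffusion for every $0<\alpha<1$, in contrast with the case $\alpha=1$ of [10].

The regularity theorems above are stated without forces. To compare like with like, Section 7 gives a short regularity proof that allows forces. It yields the exact threshold on a range of $\alpha$ containing that of [18].

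**Theorem 2.** *Let $\sqrt3-1<\alpha<1$, $0\le\beta<1$ and $\kappa>0$. Then (1.1) has a solution in $C^\infty([0,T];H^\infty)$ for every $T$, all data in $H^\infty$ and all forces in $C^\infty([0,T];H^\infty)$ if and only if $\alpha+\beta\ge1$.*

Two questions are left open: blow-up with $f=g=0$, and the supercritical exponents with $\beta\ge\alpha$. Our forces are not claimed to have compact support in space.

### The method

The $n$-th wave is approximately $-\lambda_n^{-h}\sin\big(\lambda_n(y+s_nx)\big)$, a stack of layers with small tilt $s_n$. Where hot fluid lies under cold, a new wave grows from a seed smaller than every power of $\lambda_n^{-1}$. The tilt drives a shear that compresses the new wave and turns its crests. We stop just after the crests pass the horizontal, and repeat.

This mechanism of growth and shear comes from the work of Córdoba and Martínez-Zoroa on the porous media equation [7]. Related cascades were used for Navier–Stokes with weak dissipation in [8]. We also use the idea from [2] of smoothing between stages. Correcting the phases along with the amplitudes is an idea from nonlinear geometric optics [4].

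One stage proceeds at rate $s_n^2\lambda_n^{1-\alpha-h}$, which must exceed the diffusion rate $\lambda_{n+1}^\beta$. Near the critical line this forces $h\approx0$ and $\lambda_{n+1}=\lambda_n^q$ with $q\approx1$.

This is the main difficulty. In [2] the frequencies are exponentially separated, and the non-oscillatory part of a wave's self-interaction is put into the force. Here that part is too large and must be solved for. It could then excite instabilities of the older waves, which are much faster than the cascade. Three devices deal with this.

1. Each new wave is repeated across the crests of the previous $J$ waves, where $J$ is large and fixed. Their phases become independent variables. In this class of functions all the older dynamics is slow.
2. After each stage the oldest phase is absorbed into the background, so the number of variables stays bounded.
3. The final amplitude of each wave is chosen, as a function of its wave vector, to make its strain uniform. This stops errors in the tilt from accumulating.

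## 2. Scales, profiles and states

### 2.1. Scales

Fix $\rho$ with $\beta<\rho<\alpha$ and $h:=1-\alpha-\rho>h_0$. Put $c=\min(h,\rho^2/240)$, and let $\epsilon$ be a sufficiently small absolute multiple of $c$. Then take $q>1$ close to $1$, and an integer $J$ with $\rho/50\le q^{-J}\le\rho/40$. Define
$$
\lambda_j=\exp(q^j),\qquad k_j=\lambda_{j-1},\qquad s_j=k_j/\lambda_j,\qquad R_j=s_j^{-\epsilon},
$$
$$
\Theta_j=\lambda_j^{-h},\qquad W_j=k_j\lambda_j^{-\alpha}\Theta_j=s_j\lambda_j^\rho,\qquad U_j=W_j/\lambda_j,\qquad \Gamma_j=k_jU_j=s_j^2\lambda_j^\rho .
$$
Wave $j$ will have wave vector about $(k_j,\lambda_j)$, temperature $\Theta_j$, vorticity $W_j$, velocity $U_j$ and horizontal strain $\Gamma_j$.

The sequences $s_j$, $\Theta_j$, $U_j$ and $U_j/\Theta_j=s_j\lambda_j^{-\alpha}$ decrease and are at most $1$. The sequences $W_j$, $\Gamma_j$ and $s_j\Gamma_j$ increase and are at least $1$.

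At stage $n$ we abbreviate
$$
N=n+1,\quad b=n-J,\quad \lambda=\lambda_n,\quad M=\lambda_N/\lambda_n,\quad R=\sqrt{R_nR_N}\le M^\epsilon,\quad \mu=R\lambda_b .
$$
Here $M$, $R$, $\mu$ and $R_N/R=R/R_n$ are fixed positive powers of $\lambda$. For $q$ close enough to $1$, comparison of exponents gives
$$
\begin{gathered}
\lambda_j/\lambda_{j-1}\ge\Gamma_j/\Gamma_{j-1}\ge M^{2c}\quad(j\ge b),\qquad s_n/s_N\le R_n^{1/2},\qquad s_n\le M^{-3/4},\\
\lambda_b^{\alpha-\rho}\ge M^5,\qquad \lambda_b^{h-h_0}\ge M,\qquad \Gamma_{n-1}\ge\mu^{10},\qquad \Gamma_{n-1}\ge\lambda_N^\beta .
\end{gathered}\tag{2.1}
$$
In particular $M\le\mu$. We put $\tilde k_b=\mu$, and $\tilde k_j=k_j$ for $j>b$.

### 2.2. Profiles

A *profile* is a smooth function of $z$ and of angles $\phi_{b+1},\dots,\phi_N\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Write $\partial_j=\partial/\partial\phi_j$.

Let $\mathbb E_i$ be the average over all $\phi_j$ with $j>i$. Set $\Pi_b=\mathbb E_b$ and $\Pi_i=\mathbb E_i-\mathbb E_{i-1}$ for $i>b$. A profile has *level $i$* if it is fixed by $\Pi_i$. Thus level $b$ consists of the functions of $z$ alone.

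*Phases* are real profiles $\Phi_i(z,\phi_{b+1},\dots,\phi_{i-1})$. They define wave vectors and a gradient by
$$
\nabla^{[b]}=\partial_z,\qquad \xi_i=\nabla^{[i-1]}\Phi_i,\qquad \nabla^{[i]}=\nabla^{[i-1]}+\xi_i\partial_i,\qquad \nabla=\nabla^{[N]} .
$$
By induction the two components of $\nabla^{[i]}$ commute. Since $\xi_i$ depends only on earlier angles, $\nabla$ commutes with every $\Pi_j$. We write $\Delta=\nabla\cdot\nabla$ and $(v_1,v_2)^\perp=(-v_2,v_1)$.

The physical phases are $\varphi_i(z)=\Phi_i(z,\varphi_{b+1}(z),\dots,\varphi_{i-1}(z))$. The *realization* of a profile is $F^\sharp(z)=F(z,\varphi(z))$. It satisfies $\partial_zF^\sharp=(\nabla F)^\sharp$.

### 2.3. Notation for estimates

Derivatives $D^l$ of order $l$, distances and cubes refer to the coordinates $(\lambda_bz,\phi)$. The radius of a cube is half its side. We write
$$
F=\mathcal O(A)\quad\text{if}\quad |D^lF|\le C_{l,\eta}\,\lambda^\eta R^lA\ \text{ for all } l\ge0,\ \eta>0 .
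$$
For functions of $z$, $\mathcal O_2(A)$ denotes the same bounds in $L^2(dz)$. By Sobolev embedding, $\mathcal O_2(A)$ implies $\mathcal O(\mu A)$.

We write $F\prec A$ if $F=\mathcal O(R^CA)$ with an **absolute** exponent $C$. Vector bounds are read componentwise. By the choice of $\epsilon$, each such $R^C$ is at most $M^{c/100}$.

The expansions below have a fixed large order $P$. The constants $C_{l,\eta}$ may depend on $P$ and on the fixed parameters, but not on $n$ or on the state. We always take $n$ large, depending on $P$. A quantity is *negligible* if it is of size $\lambda^{C'-c'P}$, with $C'$ and $c'>0$ independent of $P$.

We use two elementary facts.

**(I)** Suppose that $F=\mathcal O(\lambda^{C'})$ and $|F|\le A$, either everywhere or on a cube of radius at least $1/R$. If $A\ge\lambda^{-C'}$ is constant in space, then $F=\mathcal O(A)$ there. This follows by interpolating with a derivative of very high order. The same holds for $\mathcal O_2$.

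**(F)** If $F=\mathcal O(A)$ and $A$ is independent of $\phi_i$, then the $m$-th Fourier coefficient of $F$ in $\phi_i$ is $\mathcal O(|m|^{-10}R^{10}A)$ for $m\ne0$. Multipliers in $\phi_i$ of order at most $2$ can therefore be estimated mode by mode, at a cost $R^C$.

### 2.4. States

Define
$$
\mathfrak a_j(\xi)=\Gamma_j|\xi|^{2+\alpha}\xi_x^{-2}\xi_y^{-1},\qquad\text{so that}\quad \mathfrak a_j(k_j,\lambda_j)=(1+o(1))\Theta_j .
$$
A *state of order $n$* consists of functions $u_b(z),\theta_b(z)$ with $\nabla\cdot u_b=0$ and, for $b<i\le n$, phases $\Phi_i$ and real profiles $\theta_i,\psi_i$ of level $i$. They must satisfy the following four conditions.

**(S1) Smoothness.** Each $\Phi_i$ is a linear function of $z$ with coefficients at most $\lambda^2$, plus a profile $\tilde\Phi_i$. For all $l$,
$$
\|D^l(\tilde\Phi_i,\theta_i,\psi_i)\|_{L^\infty}+\|D^l(u_b,\theta_b)\|_{L^2}\le \bar C_l\lambda^2R_n^l .
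$$
The sequence $\bar C_l$ depends only on $J$ and on fixed cutoff functions (see Sections 3 and 6.2).

**(S2) Sizes.** We have $\|(u_b,\theta_b)\|_{L^2}\le\lambda_b$ and, everywhere,
$$
|\theta_i|\le n\Theta_i,\quad |\Delta\psi_i|\le R_n^4W_i,\quad |\xi_i|\le n\lambda_i,\quad |\xi_{i,x}|\le R_nk_i,\quad |\partial_j\Phi_i|\le R_nk_i/k_j .
$$

**(S3) Supports.** There are compact sets $E_i$ in the domain of $\Phi_i$, with $E_{i+1}\subset E_i\times\mathbb T$, such that $\theta_i$ and $\psi_i$ are supported in $E_i\times\mathbb T$. On $E_i$ we have $|z|\le n$ and $|\xi_{i,y}|\ge\lambda_i/n$.

**(S4) The last wave.** The set $E_n$ contains a cube of radius $1/R_n$, with centre $\mathbf p$. There is a function $\chi_n:E_n\to[0,1]$, equal to $1$ on this cube, such that on $E_n\times\mathbb T$
$$
\Big|\frac{\xi_{n,x}}{k_n}-1\Big|\le\frac1{R_n},\qquad \Big|\frac{\xi_{n,y}}{\lambda_n}-1\Big|\le\frac1n,\qquad |\theta_n+\chi_n\mathfrak a_n(\xi_n)\sin\phi_n|\le R_n^{-6}\Theta_n .
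$$

The realization of a state $\mathcal S$ is
$$
\mathcal S^\sharp=\Big(u_b+\sum_{i>b}\nabla^\perp\psi_i,\ \ \theta_b+\sum_{i>b}\theta_i\Big)^\sharp .
$$
With $\mathbb P$ the Leray projector, write the unforced system for $Z=(u,\theta)$ as $\partial_tZ=\mathcal F(Z)$, where
$$
\mathcal F(Z)=\big(\mathbb P(\theta e_2-u\cdot\nabla u)-\Lambda^\alpha u,\ -u\cdot\nabla\theta-\kappa\Lambda^\beta\theta\big).
$$

**Proposition 3.** *For every integer $K\ge10$ there is $n(K)$ with the following property. Let $\mathcal S$ be a state of order $n\ge n(K)$. Then there are a time $\tau\in[\Gamma_n^{-1},2\Gamma_n^{-1}]$, a state $\mathcal S'$ of order $n+1$, and a piecewise continuous path $Z=(u,\theta):[0,\tau]\to H^\infty$ with $\nabla\cdot u=0$, such that $Z(0)=\mathcal S^\sharp$, $Z(\tau)=\mathcal S'^\sharp$ and*
$$
\Big\|Z(t)-Z(0)-\int_0^t\mathcal F(Z)\Big\|_{L^2}\le\lambda^{-K},
$$
$$
\|Z(t)\|_{H^l}\le\lambda^{2l+2}\quad(l\le K),\qquad \|\theta(t)-\theta(0)\|_{C^{h_0}}\le M^{-1/2}.
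$$

Sections 4–6 prove this proposition. We first deduce the main theorem.

## 3. Proof of Theorem 1

**The approximate solution.** For a large $n=n_0$, take $\Phi_i=k_ix+\lambda_iy$ and
$$
\theta_n=-\chi(z)\,\mathfrak a_n(k_n,\lambda_n)\sin\phi_n ,
$$
where $\chi$ is a fixed cutoff equal to $1$ near the origin. Let all other components vanish, and let $E_i$ be $\operatorname{supp}\chi$ times a torus. This is a state, provided the $\bar C_l$ are large enough.

Apply Proposition 3 for all $n\ge n_0$, with $K_n=\max\{K\le n:n(K)\le n\}$. Then $K_n\to\infty$. Concatenation gives a path $Z$ on $[0,T)$, where $T\le2\sum\Gamma_n^{-1}<\infty$. Its temperature is bounded in $C^{h_0}$, because $\sum_n s_{n+1}^{1/2}<\infty$.

**Large gradients.** We show that every state of large order satisfies
$$
\|\partial_y\theta^\sharp\|_{L^\infty}\ge\tfrac12\lambda_n^{1-h}.\tag{3.1}
$$
We claim that for $b\le j<n$ there is a vertical segment of length at least $(nR_n\lambda_j)^{-1}$ on which $(z,\varphi_{b+1},\dots,\varphi_j)$ lies in the projection of the cube in (S4). This is clear for $j=b$.

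On such a segment, (S2) and (S3) give $\lambda_{j+1}/n\le|\partial_y\varphi_{j+1}|\le n\lambda_{j+1}$. So $\varphi_{j+1}$ winds around $\mathbb T$ many times. This yields the next segment and, for $j=n-1$, a point where $\varphi_n\equiv0$.

At that point $\xi_{n,y}\partial_n\theta_n=-(1+o(1))\lambda_n\Theta_n$, by (S4) and interpolation in $\phi_n$. All other terms of $\nabla_y\theta$ are $\prec\lambda_{n-1}\Theta_{n-1}+\mu^3$, by (S2) and (I). This proves (3.1).

**Making the force smooth.** Call a quantity *small* if, on the $n$-th stage, it is $O(\lambda_n^{-K})$ for every $K$ as $n\to\infty$.

Divide the $n$-th stage into intervals of length between $\lambda_n^{-20}$ and $2\lambda_n^{-20}$. Let $0=T_0<T_1<\cdots$ be all the nodes. Let $Z_j$ be the exact unforced solution with $Z_j(T_j)=Z(T_j)$. Since $\|Z(T_j)\|_{H^3}\le\lambda_n^8$, the standard energy method shows that $Z_j$ exists on $[T_j,T_{j+2}]$, with $\|Z_j\|_{H^l}\le C_l\|Z(T_j)\|_{H^l}$ for $l\ge3$.

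On this interval the defect $\mathcal E=Z-Z(T_j)-\int_{T_j}^t\mathcal F(Z)$ is small in $L^2$. By interpolation it is small in every $H^l$. Hence $Z-\mathcal E$ solves the unforced system with a small error. The $L^2$ energy estimate for differences shows that $Z-Z_j$ is small in $L^2$, and therefore in every $H^l$. By the equation, all time derivatives of $Z_j-Z_{j-1}$ are also small in every $H^l$ on $[T_j,T_{j+1}]$.

Put $\tilde Z=Z_0$ on $[T_0,T_1]$, and
$$
\tilde Z=Z_{j-1}+\vartheta\Big(\frac{t-T_j}{T_{j+1}-T_j}\Big)(Z_j-Z_{j-1})\quad\text{on }[T_j,T_{j+1}],\ j\ge1,
$$
where $\vartheta$ is smooth, equals $0$ near $0$ and equals $1$ near $1$. Then $\tilde Z\in C^\infty([0,T);H^\infty)$.

The force $(f,g)=\partial_t\tilde Z-\mathcal F(\tilde Z)$ is small together with all its derivatives. It therefore extends smoothly to $t=T$ and vanishes there to infinite order. These bounds do not depend on $n_0$, so increasing $n_0$ makes the force as small as we wish in a given norm.

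Finally, $\tilde Z-Z$ is small in $H^3$, so the Hölder bound and the gradient growth (3.1) pass to $\tilde Z$. ∎

## 4. The leading-order evolution

Fix a state of order $n$, and mark its components with a superscript $0$. By (S1), (S2) and (I), we have $(u_b^0,\theta_b^0)=\mathcal O_2(\mu)$ and
$$
\theta_i^0=\mathcal O(\Theta_i),\quad \Delta\psi^0_i\prec W_i,\quad \xi_i^0=\mathcal O(\lambda_i),\quad \xi^0_{i,x}\prec k_i,\quad \partial_j\Phi_i^0\prec k_i/k_j .\tag{4.1}
$$
The last bound implies $\Pi_j\Phi_i^0\prec k_i/k_j$ for $j>b$.

### 4.1. The old waves

We keep $u_b^0$, $\theta_b^0$, $\theta_i^0$ and $\Phi_i^0$ constant in time for $i\le n$, and let the vorticities relax. Define
$$
\mathcal D_i=|\xi_i^0|^\alpha|\partial_i|^\alpha,\qquad \mathcal A_i=\xi^0_{i,x}|\xi_i^0|^{-\alpha}\partial_i|\partial_i|^{-\alpha},\tag{4.2}
$$
$$
\omega_i^0(t)=\mathcal A_i\theta_i^0+e^{-t\mathcal D_i}\big(\Delta\psi_i^0-\mathcal A_i\theta_i^0\big).
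$$
Then $(\partial_t+\mathcal D_i)\omega_i^0=\xi^0_{i,x}\partial_i\theta_i^0$.

Since $\|\partial_i|\partial_i|^{-\alpha}F\|_\infty\le C\|\partial_i^2F\|_\infty$, we have $\mathcal A_i\theta_i^0=\mathcal O(R^3W_i)$. The semigroup is a contraction on $L^\infty(\mathbb T)$. Hence
$$
|\omega_i^0|\le2R_n^4W_i,\qquad \omega_i^0\prec W_i .\tag{4.3}
$$

### 4.2. The new phase

To leading order, the relaxed horizontal velocity of wave $n$ is
$$
V=-\xi^0_{n,x}\xi^0_{n,y}|\xi_n^0|^{-2-\alpha}|\partial_n|^{-\alpha}\theta_n^0 .
$$
By interpolation in $\phi_n$, the error in the last inequality of (S4) is at most $R^{-3}\Theta_n$ in $C^2(\mathbb T)$. The definition of $\mathfrak a_n$ then gives, on $E_n\times\mathbb T$,
$$
V=\chi_n\frac{\Gamma_n}{\xi^0_{n,x}}\sin\phi_n+O(R^{-3}U_n)\quad\text{in }C^1(\mathbb T).
$$
By (I), $V=\mathcal O(U_n)$. Thus $\nabla^{[n-1]}V\prec M^{-2c}U_n(k_n,\lambda_n)$, and everywhere
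$$
|\nabla_xV|\le C\Gamma_n,\qquad |\nabla_yV|\le C\Gamma_n/s_n .
$$
Let $Q_j$ be the cube of radius $j/R$ centred at $(\mathbf p,0)$, in the variables $(z,\phi_{b+1},\dots,\phi_n)$. On $Q_4$,
$$
\nabla_xV=\Gamma_n\big(1+O(R^{-2})\big),\qquad \nabla_yV=\Gamma_n\frac{\xi^0_{n,y}}{\xi^0_{n,x}}\big(1+O(R^{-2})\big).\tag{4.4}
$$

Define
$$
k_*=\lambda_N\frac{\xi^0_{n,x}(\mathbf p)}{\xi^0_{n,y}(\mathbf p)},\qquad \tau=\Gamma_n^{-1}\Big(1+\frac{k_N}{k_*}\Big),\qquad \Phi_N^0=k_*(tV-x)\quad(0\le t\le\tau).
$$
Here $k_*=(1+o(1))s_n\lambda_N\le2R_n^{1/2}k_N$, and $k_N/k_*$ is bounded by a negative power of $\lambda$. Everywhere we have
$$
|\xi^0_{N,x}|\le Ck_*,\qquad |\xi^0_{N,y}|\le C\Gamma_nt\,\lambda_N,\qquad |\partial_j\Phi_N^0|\le C\Gamma_nt\,k_*/k_j .\tag{4.5}
$$

Interpolating in (S1), with $R_n$ in place of $R$, gives $|D\xi_n^0|\le C_\eta\lambda^\eta R_n\lambda_n$. Together with (S4), this shows that the relative variation of $\xi^0_{n,y}/\xi^0_{n,x}$ on $Q_4$ is bounded by a negative power of $\lambda$. By (4.4), on $Q_4$,
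$$
\xi^0_{N,x}=k_*\big(\Gamma_nt-1+O(R^{-2})\big),\qquad \xi^0_{N,y}=\Gamma_nt\,\lambda_N\big(1+o(1/n)\big),\tag{4.6}
$$
$$
(\xi_N^0)^\perp\cdot\xi_n^0=-(1+o(1))k_*\lambda_n .\tag{4.7}
$$
Since $R^2=R_nR_N$, at the final time we obtain, on $Q_4$,
$$
\xi^0_{N,x}(\tau)=k_N\big(1+o(1/R_N)\big),\qquad \xi^0_{N,y}(\tau)=\lambda_N\big(1+o(1/n)\big).\tag{4.8}
$$

### 4.3. The new amplitude

Define $r_*$ by $M^{-\alpha}r_*^{-1-\alpha}=(\log\lambda)^2$. Since $\alpha<1$, we have $M^{-1/2}\le r_*=o(1)$. Put
$$
t_*=r_*/\Gamma_n,\qquad r=r(t)=\max(\Gamma_nt,r_*),\qquad \sigma_*=\Gamma_nM^{-\alpha}r^{-2-\alpha}.
$$
Write $\tilde\lambda_N=r\lambda_N$, and $\tilde\lambda_i=\lambda_i$ for $i\le n$. For $t\ge t_*$, (4.6) gives $|\xi_N^0|=(1+o(1))\tilde\lambda_N$ on $Q_4$.

There we define $\mathcal D_N$ and $\mathcal A_N$ by (4.2), and set
$$
B^0=|\xi_N^0|^{-2}\big((\xi_N^0)^\perp\cdot\xi_n^0\big)\partial_n\theta_n^0,\qquad \sigma=-B^0\xi^0_{N,x}|\xi_N^0|^{-\alpha},\qquad w=\exp\Big(-\int_t^\tau\sigma\,dt'\Big).
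$$
The function $\sigma$ is the growth rate of the new wave. On $Q_4$ we have $\partial_n\theta_n^0=-(1+o(1))\Theta_n$. So (4.6), (4.7) and (I) give
$$
\sigma=(1-r+o(1))\sigma_*,\qquad \sigma=\mathcal O(\sigma_*).
$$
The integral of $\sigma_*$ over $[t_*,\tau]$ is at most $(\log\lambda)^2$. Its integral over $[t_*,2t_*]$ is at least a constant times $(\log\lambda)^2$, and its integral over $\{r\ge1/2\}$ is $o(1)$. Therefore, for $t_*\le t'\le t\le\tau$ and some $c_1>0$,
$$
\int_{t'}^t\sigma\ge-o(1),\qquad w\le2,\qquad w(t_*)\le e^{-c_1(\log\lambda)^2},\qquad w=\mathcal O(w).\tag{4.9}
$$
The last bound holds because derivatives of $w$ bring down only powers of $R$ and factors $\lambda^\eta$.

Let $E_N=Q_2$. Choose a cutoff $\chi_N=\mathcal O(1)$ with values in $[0,1]$, supported in $Q_2$ and equal to $1$ on $Q_1$. For $t\ge t_*$ put
$$
\theta_N^0=-\chi_N\,\mathfrak a_N\big(\xi_N^0(\tau)\big)\,w\sin\phi_N,\qquad \omega_N^0=\mathcal A_N\theta_N^0 .
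$$
For $t<t_*$ put $\theta_N^0=\omega_N^0=0$. By (4.9), the jumps at $t_*$ are smaller than every power of $\lambda^{-1}$. By (4.8) and (I), for $t\ge t_*$,
$$
\theta_N^0=\mathcal O(\Theta_Nw),\qquad \omega_N^0\prec r^{-\alpha}W_Nw,\qquad \partial_t\theta_N^0=\sigma|\partial_N|^{-\alpha}\theta_N^0 .
$$

## 5. The profile equations

### 5.1. Configurations

A *configuration* $Y$ consists of time-dependent functions $u_b,\theta_b$ and $\Phi_i,\theta_i,\omega_i$ ($b<i\le N$) on $[0,\tau]$. We require that $u_b$ is divergence free, that $\theta_i$ and $\omega_i$ have level $i$ and support in $E_i\times\mathbb T$, and that $\theta_N=\omega_N=0$ for $t<t_*$. Section 4 defines a configuration $Y^0$.

In place of $\omega_N$ we use the unknown $v=\omega_N-\mathcal A_N\theta_N$. Put $\nu_i=(\Gamma_{i-1}/\Gamma_{n-1})^{1/2}$ for $i\le n$, and $\nu_N=r$. We divide the unknowns into five groups and give each a unit.

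| Group | Unknown | Unit |
|---|---|---|
| 1 | $u_b,\ \theta_b$ | $1$, in $\mathcal O_2$ |
| 1 | $\theta_i$, for $b<i\le n$ | $\Theta_i$ |
| 1 | $\Pi_j\Phi_i$, for $b\le j<i\le N$ and $j<n$ | $\nu_ik_i/\tilde k_j$ |
| 2 | $\omega_i$, for $b<i\le n$ | $W_i$ |
| 3 | $\Pi_n\Phi_N$ | $rk_N/k_n$ |
| 4 | $v$ | $r^{-\alpha}W_Nw$ |
| 5 | $\theta_N$ | $\Theta_Nw$ |

Two configurations *differ by $(d_1,\dots,d_5)$* if each difference in group $j$ is $\mathcal O(d_j\cdot\text{unit})$, uniformly in time. We write $d=\max_jd_j$. Put $\delta=M^{-c/2}$, and call $Y$ *admissible* if it differs from $Y^0$ by $(\delta,\dots,\delta)$.

**Lemma 4.** *If admissible $Y,Y'$ differ by $(d_1,\dots,d_5)$, then $\xi_i-\xi_i'\prec d\nu_i(k_i,\lambda_i)$ for all $i$.*

*Proof.* We use induction on $i$ and the identity
$$
\xi_i-\xi_i'=\nabla(\Phi_i-\Phi_i')+\sum_{b<j<i}(\xi_j-\xi_j')\,\partial_j\Phi_i' .
$$
By the induction hypothesis for $Y'=Y^0$, the earlier wave vectors of $Y$ obey (4.1). The first term is therefore $\prec d\nu_i(k_i,\lambda_i)$, since $\lambda_jk_i/k_j\le\lambda_i$.

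For $i\le n$, the sum is controlled by $\partial_j\Phi_i'\prec k_i/k_j$ and $\nu_j\le M^{-c}\nu_i$. The factor $M^{-c}$ absorbs the new loss $R^C$, so the exponent of $R$ does not grow with $i$. For $i=N$ use $\partial_j\Phi_N'\prec rk_N/k_j$. ∎

For admissible $Y$ it follows that
$$
\xi_i=\mathcal O(\tilde\lambda_i),\qquad \xi_{i,x}\prec k_i,\qquad |\xi_i|\ge\tilde\lambda_i/(2n)\ \text{ on }E_i .
$$
For $i=N$ the last bound requires $t\ge t_*$. Consequently, for $j>b$,
$$
F=\mathcal O(A)\quad\Longrightarrow\quad \nabla^{[j]}F\prec(k_j,\tilde\lambda_j)A .\tag{5.1}
$$
Also $\lambda_{i-1}/\tilde\lambda_i\le M^{-2c}$ for all $i>b$.

### 5.2. Fractional powers and the stream function

Let $0\le\gamma<1$. For an amplitude $a$ and a phase $\varphi$ on $\mathbb R^2$, define
$$
\mathcal L[a,\varphi](z)=\sum_{|I|<P}\frac{(\partial^I|\cdot|^\gamma)(\nabla\varphi(z))}{I!}\,(-\mathrm i\partial_{z'})^I\Big[a(z')e^{\mathrm i(\varphi(z')-\varphi(z)-\nabla\varphi(z)\cdot(z'-z))}\Big]_{z'=z}.
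$$
This is a universal expression in the derivatives of $a$ and of $\nabla\varphi$. Reading these derivatives as the profile gradient, define on level $i$
$$
L_i^\gamma\sum_{m\ne0}F_me^{\mathrm im\phi_i}=\sum_{m\ne0}\mathcal L[F_m,m\Phi_i]\,e^{\mathrm im\phi_i}.
$$
Next put $G_{i,0}=-|\xi_i|^{-2}|\partial_i|^{-2}$ and $\mathcal R_i=\Delta-|\xi_i|^2\partial_i^2$, and define
$$
G_i=G_{i,0}\sum_{0\le j<P}(-\mathcal R_iG_{i,0})^j .
$$
These operators preserve real-valuedness, the level, and support in $E_i\times\mathbb T$. They are local in all variables except $\phi_i$.

**Lemma 5.** *Let $Y$ be admissible. Let $F=\mathcal O(A)$ have level $i$ and support in $E_i\times\mathbb T$, where $A\le\lambda^2$ is independent of $\phi_i$. Then*
$$
(L_i^\gamma-|\xi_i|^\gamma|\partial_i|^\gamma)F\prec M^{-c}\tilde\lambda_i^\gamma A,\qquad (G_i-G_{i,0})F\prec M^{-c}\tilde\lambda_i^{-2}A .
$$
*The profiles $\Delta G_iF-F$ and $G_i\Delta F-F$ are negligible. The function $\Lambda^\gamma F^\sharp-(L_i^\gamma F)^\sharp$ is negligible in $L^2$.*

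*Proof.* Put $\ell=|m|\tilde\lambda_i$ and $\ell'=R\lambda_{i-1}$. Each derivative of $F_m$ or $\xi_i$ costs $\ell'$.

In the $I$-th term of $\mathcal L$, every factor from the exponential contains at least two derivatives of the phase. There are thus at most $|I|/2$ such factors, and the term costs $\ell^\gamma(\ell'/\ell)^{|I|/2}$. With (F), this proves the first bound.

Every term of $\mathcal R_i$ contains a derivative $\nabla^{[i-1]}$. So $\mathcal R_iG_{i,0}$ and $G_{i,0}\mathcal R_i$ cost $R^C\lambda_{i-1}/\tilde\lambda_i\le M^{-c}$. The claims about $G_i$ follow from this and from
$$
\Delta G_i=1-(-\mathcal R_iG_{i,0})^P,\qquad G_i\Delta=1-(-G_{i,0}\mathcal R_i)^P .
$$

For the last claim, put $\varphi=m\varphi_i$. Split $F_m^\sharp$ by a partition of unity at scale $\varrho=(\ell\ell')^{-1/2}$. There are $O(n^2\ell\ell')$ pieces. Let $a$ be one of them, let $z_0\in\operatorname{supp}a$, and put $\xi_0=\nabla\varphi(z_0)$.

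Since $|\nabla^2\varphi|\le C\lambda^\eta\varrho^{-2}$, we have $ae^{\mathrm i\varphi}=He^{\mathrm i\xi_0\cdot z}$, where $H$ is a bump function at scale $\varrho$, up to factors $\lambda^\eta$. For all $\zeta\in\mathbb R^2$, the Taylor polynomial of degree $P-1$ of $\zeta\mapsto|\xi_0+\zeta|^\gamma$ has error at most $C|\xi_0|^{\gamma-P}|\zeta|^P$. Replacing $\Lambda^\gamma$ by the corresponding differential operator therefore causes an error in $L^2\cap L^\infty$ of at most $C\lambda^\eta\ell^\gamma(\ell'/\ell)^{P/2}$ times the size of $F_m$.

At $z_0$ this differential operator gives exactly $\mathcal L[a,\varphi]e^{\mathrm i\varphi}$. Outside $\operatorname{supp}a$ both expressions vanish. Use the $L^\infty$ bound on the support, letting $z_0$ vary, and the $L^2$ bound outside it. Summing over the pieces and over $m$ finishes the proof. ∎

For an admissible configuration define $\psi_i=G_i\omega_i$ and $u_i=\nabla^\perp\psi_i$ for $i>b$, and $\omega_b=\operatorname{curl}u_b$. Let $u,\theta,\omega$ be the sums over all levels. Then $u_b,\theta_b\prec\mu^2$ and $\omega_b\prec\mu^3$. Moreover
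$$
\begin{gathered}
\psi_i\prec U_i/\lambda_i,\qquad u_i\prec(U_i,s_iU_i)\qquad(b<i\le n),\\
\psi_N\prec r^{-2-\alpha}wU_N/\lambda_N,\qquad u_N\prec r^{-1-\alpha}wU_N .
\end{gathered}\tag{5.2}
$$

### 5.3. The equations

Put $X_a=u_a\cdot\nabla^{[a]}$ and $X=\sum_{a=b}^NX_a$. The operator $X_a$ does not differentiate the angles after $\phi_a$. The profile equations are, for $b<i\le N$,
$$
\begin{aligned}
\partial_t\Phi_i&=-\textstyle\sum_{a<i}X_a\Phi_i,\\
\partial_t\theta_i&=-\Pi_iX\theta-\kappa L_i^\beta\theta_i,\\
\partial_t\omega_i&=-\Pi_iX\omega-L_i^\alpha\omega_i+\nabla_x\theta_i,
\end{aligned}\tag{5.3}
$$
together with
$$
\begin{aligned}
\partial_t\theta_b&=-\nabla\cdot\Pi_b(u\theta)-\kappa\Lambda^\beta\theta_b,\\
\partial_tu_b&=\mathbb P\big(\theta_be_2-\Pi_b(\omega u^\perp)\big)-\Lambda^\alpha u_b .
\end{aligned}\tag{5.4}
$$
A product of profiles of different levels has the higher of the two levels. Also $\nabla\cdot u_a=0$. Hence, with $F_j=\Pi_jF$,
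$$
\Pi_iXF=\sum_{a<i}X_aF_i+\sum_{j<i}u_i\cdot\nabla F_j+\sum_{a\ge i}\Pi_iX_aF_a,\qquad X_aF_a=\nabla\cdot(u_aF_a).\tag{5.5}
$$
For $F=\theta$ or $\omega$, every term contains a factor of level at least $i$. Since the sets $E_i$ are nested, the equations respect the support conditions.

The key cancellation is $\xi_a^\perp\cdot\xi_a=0$. With $\nabla'=\nabla^{[a-1]}$, it gives
$$
X_aF=\nabla'^\perp\psi_a\cdot\nabla'F+\partial_a\psi_a\,\xi_a^\perp\cdot\nabla'F+\partial_aF\,\nabla'^\perp\psi_a\cdot\xi_a .
$$
Each term pairs an $x$-derivative with a $y$-derivative, and at least one of the two is slow. Since $k_a\lambda_{a-1}\le\lambda_ak_{a-1}$, the operator $X_a$ costs $U_a\tilde k_{a-1}$ for $b<a\le n$. Likewise $X_N$ costs $r^{-2-\alpha}U_Nk_n$, and $U_N\le M^{-\alpha-h}U_n$. Thus for every profile $F=\mathcal O(A)$,
$$
X_aF\prec(\Gamma_{a-1}+\mu^3)A\quad(b\le a\le n),\qquad X_NF\prec M^{-h}\sigma_*A .\tag{5.6}
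$$
Note that $X_N=0$ for $t<t_*$. Similarly, if $F=\mathcal O(A)$ has level $j$ with $b<j<i$, then
$$
u_i\cdot\nabla F\prec U_ik_jA\quad(i\le n),\qquad u_N\cdot\nabla F\prec r^{-2-\alpha}wU_Nk_jA .\tag{5.7}
$$

### 5.4. Solving the equations

The equation for $v$ is obtained from (5.3) by replacing $\partial_t\theta_N$ with the right side of its own equation. We write each equation with a fixed linear operator on the left:

- $\partial_t$ in groups 1 and 3;
- $\partial_t+\mathcal D_i$ in group 2, and $\partial_t+\mathcal D_N$ in group 4;
- $\partial_t-\sigma|\partial_N|^{-\alpha}$ in group 5.

All other terms go on the right. Let $\mathcal TY$ be the solution of these linear equations, with the right sides evaluated at $Y$ and with the initial values of $Y^0$. The initial time is $0$ in groups 1–3 and $t_*$ in groups 4 and 5. After Fourier expansion in the top angle, these are ordinary differential equations in time.

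**Lemma 6.** *There is an absolute $C$ with the following properties.*

*(a) $\mathcal TY^0$ and $Y^0$ differ by $R^CM^{-c}$ in every group.*

*(b) If admissible $Y,Y'$ differ by $(d_1,\dots,d_5)$, then $\mathcal TY$ and $\mathcal TY'$ differ in group $j$ by*
$$
R^C(d_1+\dots+d_{j-1}+\delta d).
$$

*Proof.* Every term is built from the unknowns and the wave vectors by products, linear operations and smooth homogeneous functions of the wave vectors. Every bound below is a product of bounds for these factors. By telescoping and Lemma 4, the difference of a term at $Y$ and at $Y'$ obeys the same bound multiplied by $d$. If the term involves only groups before $j$, then $d$ can be replaced by $d_1+\dots+d_{j-1}$.

Call a term a *remainder* if its contribution to $\mathcal TY$ is $\prec M^{-c}\cdot\text{unit}$. Remainders satisfy both (a) and (b). We use repeatedly that $t\le r/\Gamma_n$, that $\Gamma_{n-1}/\Gamma_n\le M^{-c}$, and that $\int_{t_*}^\tau\sigma_*\le(\log\lambda)^2$.

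**Group 1: the base.** The right sides of (5.4) are $\mathcal O_2(R^C\mu^4)$. For the oscillatory terms this follows from their compact support, from $U_aW_a\le1$, and from $r^{-1-2\alpha}\le M^{3/2}$. Since $\mu^4\le\Gamma_{n-1}$, all terms are remainders.

**Group 1: the temperatures.** Let $b<i\le n$. For $b<j<i$ we have $U_ik_j\Theta_j\le\Gamma_j\Theta_i$, because $U_j/\Theta_j$ decreases. Also $u_i\cdot\nabla\theta_b\prec\mu^3\Theta_i$, and $\Theta_a\le\Theta_i$ for $a\ge i$. By (5.5)–(5.7) and $\lambda_i^\beta\le\Gamma_{n-1}$, the right side for $\theta_i$ is
$$
\prec\big(\Gamma_{n-1}+M^{-h}\sigma_*\mathbf 1_{t\ge t_*}\big)\Theta_i .
$$
It is a remainder.

**Group 1: the phases.** Consider $\Pi_j\Phi_i$ with $b<j<n$, and decompose its equation as in (5.5). By (5.6), the first and third sums are $\prec(\Gamma_{i-2}+\mu^3)k_i/k_j$. The middle sum is
$$
u_j\cdot\mathbb E_{j-1}\xi_i\prec U_js_j\lambda_i=\frac{s_j\Gamma_j}{s_i}\,\frac{k_i}{k_j}.
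$$
Since $s_j\Gamma_j$ increases, the factor $s_j\Gamma_j/s_i$ is at most $R\Gamma_{i-1}$ for $i\le n$, and at most $R\Gamma_{n-1}$ for $i=N$.

For $j=b$ the right side is
$$
-\Pi_b\sum_{a<i}u_a\cdot\Pi_a\xi_i\prec\mu^2\lambda_i\le\mu^4k_i/\tilde k_b .
$$
For $i\le n$ we have $\max(\Gamma_{i-1},\mu^5)\le\nu_i\Gamma_{n-1}$. For $i=N$, integration in time supplies the factor $\nu_N=r$. So all these terms are remainders.

**Group 2.** The equation is
$$
(\partial_t+\mathcal D_i)\omega_i=\xi_{i,x}\partial_i\theta_i+\big(|\xi_i^0|^\alpha-|\xi_i|^\alpha\big)|\partial_i|^\alpha\omega_i+H_i,\tag{5.8}
$$
where
$$
H_i=\nabla_x^{[i-1]}\theta_i-\big(L_i^\alpha-|\xi_i|^\alpha|\partial_i|^\alpha\big)\omega_i-\Pi_iX\omega .
$$
By Duhamel's formula and (F), solving gains a factor $(\lambda_i^\alpha+\Gamma_n)^{-1}$. We check that $H_i\prec M^{-c}(\lambda_i^\alpha+\Gamma_n)W_i$.

The first term of $H_i$ is $\prec\tilde k_{i-1}\Theta_i$. This suffices, because $k_i\Theta_i=\lambda_i^\alpha W_i$ and $\mu\Theta_i\le\Gamma_{n-1}W_i$. The second term is covered by Lemma 5.

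In the third term, the first two sums of (5.5) are $\prec\Gamma_{n-1}W_i$, since $U_ik_jW_j\le\Gamma_jW_i$. For the last sum use the divergence form and $U_a/U_i\le(\lambda_i/\lambda_a)^\alpha$:
$$
\nabla\cdot\Pi_i(u_a\omega_a)\prec M^{3/2}\lambda_iU_aW_a\le M^{3/2}\lambda_a^{\rho-\alpha}\lambda_i^\alpha W_i\le M^{-3}\lambda_i^\alpha W_i .
$$
Thus $H_i$ is a remainder.

At $Y^0$, the other two terms of (5.8) reproduce $\omega_i^0$. Their differences are $\prec(d_1+\delta d_2)\lambda_i^\alpha W_i$. This gives (a) and (b).

**Group 3.** By (5.6), up to remainders the equation is
$$
\partial_t\Pi_n\Phi_N=-u_n\cdot\nabla\mathbb E_{n-1}\Phi_N .
$$
The right side involves only groups 1 and 2, and it is $\prec U_ns_n\lambda_N\prec\Gamma_nk_N/k_n$. This gives (b).

At $Y^0$ the right side equals $k_*u^0_{n,1}$. By Lemma 5 and the formula for $\omega_n^0$,
$$
u^0_{n,1}-V\prec\big(M^{-c}+e^{-t\lambda_n^\alpha/4}\big)U_n .
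$$
After integration, the error is $\prec(rM^{-c}+\Gamma_n\lambda_n^{-\alpha})k_N/k_n$. Since $\Gamma_n\lambda_n^{-\alpha}\le M^{-5}\le rM^{-c}$, this gives (a).

**Group 4.** With $H_N$ defined as above,
$$
\begin{aligned}
(\partial_t+\mathcal D_N)v={}&(\xi_{N,x}-\xi^0_{N,x})\partial_N\theta_N+\big(|\xi_N^0|^\alpha-|\xi_N|^\alpha\big)|\partial_N|^\alpha\omega_N\\
&+H_N-(\partial_t\mathcal A_N)\theta_N+\mathcal A_N\big(\Pi_NX\theta+\kappa L_N^\beta\theta_N\big).
\end{aligned}
$$
Let $\hat W=r^{-\alpha}W_Nw$ be the unit, so that $\tilde\lambda_N^\alpha\hat W=k_N\Theta_Nw$. We have $|\partial_t\log\hat W|\le M^2\Gamma_n$ and $\tilde\lambda_N^\alpha\ge M^5\Gamma_n$. Duhamel's formula therefore turns a right side $\prec\tilde\lambda_N^\alpha\hat W$ into a solution $\prec\hat W$.

The first two terms of $H_N$ are $\prec M^{-c}\tilde\lambda_N^\alpha\hat W$. The remaining terms on the second line are $\prec M^2\Gamma_n\hat W$. This follows from (5.5)–(5.7), from $r\ge M^{-1/2}$, and from $\partial_t\xi_N^0\prec\Gamma_n(k_N,\lambda_N)$. The bounds on the temperature terms are written out under group 5. So the second line is a remainder.

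The first line vanishes at $Y^0$, and its differences are $\prec(d_1+d_3+\delta d)\tilde\lambda_N^\alpha\hat W$. This gives (a) and (b).

**Group 5.** On the $m$-th mode the propagator is $\exp\big(|m|^{-\alpha}\int_{t'}^t\sigma\big)$. By (4.9) it is $\mathcal O(w(t)/w(t'))$, uniformly in $m\ne0$. A right side $\prec(\sigma_*+\Gamma_n)\Theta_Nw$ therefore contributes $\prec\Theta_Nw$.

The terms $X_a\theta_N$ with $a\le n$, $u_N\cdot\nabla\theta_b$ and $L_N^\beta\theta_N$ are $\prec\Gamma_{n-1}\Theta_Nw$. Also $\Pi_NX_N\theta_N\prec M^{-h}\sigma_*\Theta_Nw$. These are remainders.

For $b<j\le n$, (5.7) and $U_N/\Theta_N\le M^{-\alpha}U_j/\Theta_j$ give
$$
u_N\cdot\nabla\theta_j\prec(\Gamma_j/\Gamma_n)\,\sigma_*\Theta_Nw .
$$
This is a remainder unless $j=n$.

In $u_N\cdot\nabla\theta_n$ we replace $\nabla^\perp\psi_N$ by $\xi_N^\perp\partial_N\psi_N$, then $\nabla\theta_n$ by $\xi_n\partial_n\theta_n$, and then $G_N$ by $G_{N,0}$. By (5.1) and Lemma 5, each error gains a factor $M^{-c}$. Put
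$$
B=|\xi_N|^{-2}(\xi_N^\perp\cdot\xi_n)\partial_n\theta_n .
$$
Up to remainders, $\partial_t\theta_N=B\,\partial_N|\partial_N|^{-2}\omega_N$. Since $B^0\partial_N|\partial_N|^{-2}\mathcal A_N=\sigma|\partial_N|^{-\alpha}$, this reads
$$
(\partial_t-\sigma|\partial_N|^{-\alpha})\theta_N=\partial_N|\partial_N|^{-2}\big((B-B^0)\omega_N+B^0v\big).
$$
The right side vanishes at $Y^0$, and its differences are $\prec(d_1+d_3+d_4+\delta d)\sigma_*\Theta_Nw$. This gives (a) and (b). ∎

Now set $Y^{m+1}=\mathcal TY^m$ and $\zeta=\delta^{1/10}$. We claim that $Y^{m+1}$ and $Y^m$ differ in group $j$ by
$$
\delta^{3/2}\zeta^{1-j}\zeta^{m/2}.
$$
For $m=0$ this follows from Lemma 6(a). By Lemma 6(b), each further step multiplies the bound by at most $R^C(4\zeta+\delta\zeta^{-4})\le\zeta^{1/2}$. The bounds sum to $O(\delta^{11/10})$, so all iterates are admissible and the induction is justified.

We stop at $Y=Y^{P+1}$. Since only finitely many steps are taken, the loss of derivatives in $\mathcal T$ affects only the constants. This $Y$ is admissible and solves (5.3)–(5.4) with negligible errors. Its only jump is the negligible one at $t_*$.

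## 6. Proof of Proposition 3

### 6.1. The path

Set $Z=(u^\sharp,\theta^\sharp)$. We claim that, up to negligible errors,
$$
\partial_t\varphi_i=-\sum_{a<i}(u_a\cdot\xi_i)^\sharp .\tag{6.1}
$$
If this holds for all earlier indices, the chain rule gives
$$
\Big(\partial_t+\sum_{a<i}u_a^\sharp\cdot\partial_z\Big)\varphi_i=\Big(\partial_t\Phi_i+\sum_{a<i}X_a\Phi_i\Big)^\sharp .
$$
The right side is negligible by (5.3), so (6.1) follows by induction. The same computation gives, for $F=\theta$ or $\omega$,
$$
(\partial_t+u^\sharp\cdot\partial_z)F^\sharp=(\partial_tF+XF)^\sharp ,
$$
with a negligible error supported in $|z|\le n$.

Now sum (5.3) over the levels. Add (5.4), taking the curl of its second equation, and apply Lemma 5. We find that
$$
(\partial_t+u^\sharp\cdot\partial_z+\kappa\Lambda^\beta)\theta^\sharp\qquad\text{and}\qquad(\partial_t+u^\sharp\cdot\partial_z+\Lambda^\alpha)\omega^\sharp-\partial_x\theta^\sharp
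$$
are negligible in $L^2$. By Lemma 5 again, $\operatorname{curl}u^\sharp-\omega^\sharp$ is negligible in $H^1$.

It remains to treat the velocity component $\mathcal E$ of $Z(t)-Z(0)-\int_0^t\mathcal F(Z)$. It is divergence free, and its curl is negligible in $L^2$. Subtract the integrated error of the second equation in (5.4), which is negligible in $H^1$, and call the result $\mathcal E'$.

Because $\mathbb P(u\cdot\nabla u)=\mathbb P((\operatorname{curl}u)u^\perp)$, the field $\mathcal E'$ is a sum of polynomially bounded functions supported in $|z|\le n$, possibly acted on by $\mathbb P$ or $\Lambda^\alpha$. Its Fourier transform is thus bounded by $\lambda^{C'}$ on the unit ball. For $0<\varrho<1$,
$$
\|\mathcal E'\|_{L^2}\le C\varrho\lambda^{C'}+\varrho^{-1}\|\operatorname{curl}\mathcal E'\|_{L^2}.
$$
Optimizing in $\varrho$ shows that $\mathcal E$ is negligible. Taking $P$ large in terms of $K$ gives the first estimate of the proposition.

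The $H^l$ bounds follow from (5.1), (5.2) and the base bounds. For the Hölder bound, each oscillatory level satisfies
$$
\|\theta_i^\sharp\|_{C^{h_0}}\le\lambda^\eta R^C\lambda_i^{h_0-h}\le M^{-3/4}.
$$
The base changes by $\mathcal O_2(R^C\mu^4/\Gamma_n)$, hence by at most $M^{-1}$ in $C^1$.

By Lemma 5, $Z(0)-\mathcal S^\sharp$ is negligible in every fixed $H^l$. We show next that the same holds for $Z(\tau)-\mathcal S'^\sharp$, for a state $\mathcal S'$ of order $N$. Redefining $Z$ at the two endpoints then completes the proof.

### 6.2. The new state

Take $u_b,\theta_b,\Phi_i,\theta_i,\psi_i$ at time $\tau$.

**Sizes.** By admissibility and Lemmas 4 and 5, each profile in (S2) differs from its value in Section 4 by $\prec\delta$ times its scale. For $\Delta\psi_i$ that value is $\omega_i^0(\tau)$.

For $i\le n$, the inequalities for the profiles in (S2) and (S3) therefore hold with $N,R_N$ in place of $n,R_n$, with room to spare. For the vorticity this uses (4.3). For $i=N$ they follow from (4.5), (4.8) and the formulas for $\theta_N^0$ and $\omega_N^0$.

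Moreover $w(\tau)=1$, and $\xi_N-\xi_N^0\prec\delta(k_N,\lambda_N)$. So on $Q_4\times\mathbb T$ the estimates (4.8) hold for $\xi_N$, and
$$
\theta_N+\chi_N\mathfrak a_N(\xi_N)\sin\phi_N\prec\delta\Theta_N .
$$
These are the inequalities of (S4) at order $N$, again with room to spare.

**Absorbing the oldest phase.** Substitute $\phi_{b+1}=\Phi_{b+1}(\tau,z)$ in all profiles, and pull back the sets $E_i$ and the function $\chi_N$. The new base is
$$
(u_b+u_{b+1}^\sharp,\ \theta_b+\theta_{b+1}^\sharp).
$$
Its velocity is divergence free, and its $L^2$ norm is at most $2\lambda_b\le\lambda_{b+1}/2$.

The substitution commutes with $\nabla$ and preserves the realization and the pointwise bounds. Since $\xi_{b+1}=\mathcal O(\lambda_{b+1})$, it also preserves all $\mathcal O$ bounds, now in the coordinates $(\lambda_{b+1}z,\phi_{b+2},\dots,\phi_N)$ and with the same $R$.

We also need a new marked point. Write $\mathbf p=(z_*,\phi^*_{b+1},\dots,\phi^*_{n-1})$. On the $z$-projection of $Q_1$ we have $|\partial_y\Phi_{b+1}|\ge\lambda_{b+1}/N$. So there is $z'$ with
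$$
|z'-z_*|\le2\pi N/\lambda_{b+1},\qquad \Phi_{b+1}(\tau,z')\equiv\phi^*_{b+1}\pmod{2\pi}.
$$
Put $\mathbf p'=(z',\phi^*_{b+2},\dots,\phi^*_{n-1},0)$. Both $N/R_N$ and $N\lambda_b/\lambda_{b+1}$ are $o(1/R)$. The substitution therefore maps the new cube of radius $1/R_N$ about $\mathbf p'$ into $Q_1$, where $\chi_N=1$.

**Restoring the constants in (S1).** The derivative bounds obtained so far have constants that depend on $P$. We remove this dependence by smoothing.

Let $L=(R_N/R)^{1/2}$, a positive power of $\lambda$. Fix a real Schwartz function $\varsigma$ on $\mathbb R$ with integral $1$ and all higher moments zero. Fix a cutoff $\vartheta_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Convolve $\tilde\Phi_i,\theta_i,\psi_i$ and the base, in each of their new coordinates, with the kernel
$$
x'\mapsto R_N\,\varsigma(R_Nx')\,\vartheta_0(R_Nx'/L).
$$
Before convolution these functions have norm at most $\lambda_N^2$. Letting all derivatives fall on the kernel gives (S1) at order $N$, with constants depending only on $l$, $J$, $\varsigma$ and $\vartheta_0$. We take $\bar C_l$ at least this large.

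By Taylor's formula, the convolution changes each function by $\mathcal O(\lambda^{-K'})$ for every $K'$, and the base by $\mathcal O_2(\lambda^{-K'})$. So it changes the wave vectors and the realization negligibly. It preserves levels and the divergence condition.

Finally, replace each $E_i$ by its closed neighbourhood of radius $L/R_N=1/(LR)$ in the maximum norm. The new sets are nested, lie in $|z|\le N$, and contain the new supports. Over this distance $\xi_i$ varies by at most $C\lambda^\eta\lambda_i/L$, so (S3) persists. The new $E_N$ lies in the pullback of $Q_3$, so (S4) persists. We have obtained a state $\mathcal S'$ of order $N$. ∎

## 7. Proof of Theorem 2

If $\alpha+\beta<1$, then $\beta<\alpha$. Theorem 1 and uniqueness of smooth solutions show that global regularity fails.

Let $\alpha+\beta\ge1$, and consider a local smooth solution. The energy estimate and the maximum principle bound $\|u\|_{L^2}$ and $\|\theta\|_{L^\infty}$. It suffices to bound $\|\nabla\theta\|_{L^\infty}$. Indeed, the vorticity $\omega$ is then bounded by the maximum principle, and the Beale–Kato–Majda argument continues the solution. In this section $\nabla$ is the ordinary gradient.

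**Lower bounds for the dissipation.** We follow Constantin and Vicol [5]. Let $0<\gamma<1$, and let $\mathcal K_\varrho$ be the kernel $c_\gamma|z|^{-2-\gamma}$ of $\Lambda^\gamma$, smoothly cut off to $|z|\ge\varrho$. At a point where $F=\|F\|_\infty$,
$$
\Lambda^\gamma F\ge c_1\varrho^{-\gamma}F-|\mathcal K_\varrho*F| .
$$
Integrate by parts in the last term and optimize in $\varrho$. At that point we obtain:

- $\Lambda^\gamma F\ge c_2m^\gamma F$, if $F$ has frequencies comparable to $m$;
- $\Lambda^\gamma F\ge c_2F^{1+\gamma/2}$, if $F$ is the curl of a field bounded in $L^2$.

**Frequency-localized estimates.** For dyadic $m\ge1$, let $\Delta_m$ and $S_m$ be the inhomogeneous Littlewood–Paley and low-pass projections. On an interval of existence $[0,T']$, put
$$
a_m=m\sup_t\|\Delta_mu\|_\infty,\qquad b_m=\sup_t\|\Delta_m\theta\|_\infty,\qquad \tilde a_m=\sum_{m/C\le l\le Cm}a_l .
$$
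The two expressions
$$
\Delta_m(u\cdot\nabla\omega)-S_mu\cdot\nabla\Delta_m\omega,\qquad S_m(u\cdot\nabla\omega)-S_mu\cdot\nabla S_m\omega
$$
are bounded in $L^\infty$ by a constant times
$$
\mathcal Q_m=\tilde a_m\sum_{l\le Cm}a_l+m^2\sum_{l\ge m}l^{-2}\tilde a_l^2 .
$$
To see this, note that interactions of two frequencies much smaller than $m$ cancel. Those with largest frequency comparable to $m$ are covered by the usual commutator estimate. For two high frequencies, use $u\cdot\nabla\omega=\operatorname{curl}\operatorname{div}(u\otimes u)$.

The maximum principle and the two lower bounds now give $a_1\le C$ and, for $m\ge2$,
$$
a_m\le Cm^{-1}+Cm^{-\alpha}(mb_m+\mathcal Q_m),\qquad \sup_t\|S_m\omega\|_\infty\le C(m+\mathcal Q_m)^{2/(2+\alpha)}.\tag{7.1}
$$
The constants include the data and the forces, and do not depend on $T'$.

**The velocity is bounded in $C^\alpha$.** Since $\alpha>\sqrt3-1$, we can choose $\gamma_0$ with $2/(2+\alpha)<\gamma_0<\alpha$. For a large $m_0$, make the bootstrap assumption
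$$
a_m\le(m+m_0)^{\gamma_0}\quad\text{for all }m .
$$
It holds for small $T'$. The constants in the next two paragraphs do not depend on $m_0$.

Suppose $a_m\le Cm^\gamma$ for $m\ge Cm_0$, where $1-\alpha\le\gamma\le\gamma_0$. After enlarging $C$, we have $\mathcal Q_m\le Cm^{\gamma_0+\gamma}\log m$ for $m\ge Cm_0$. By (7.1), we may replace $\gamma$ by $\max\big(1-\alpha,\ \gamma-(\alpha-\gamma_0)/2\big)$. After finitely many steps, $a_m\le Cm^{1-\alpha}$ and $\mathcal Q_m\le Cm$ for $m\ge Cm_0$.

The second bound in (7.1) then gives $a_m\le C(m+m_0)^{2/(2+\alpha)}$ for all $m$. For large $m_0$ this strictly improves the bootstrap assumption.

Fix such an $m_0$. Then $a_m\le Cm^{1-\alpha}$ for all $m$, on the whole interval of existence.

**The temperature.** We claim that $a_m\le Cm^{\gamma_1}$ for some $0<\gamma_1<\beta$. If $\alpha+\beta>1$, take $\gamma_1=1-\alpha$.

If $\alpha+\beta=1$, we use Silvestre's theorem [14], as in [13]. It states that for $0<\beta<1$, a bounded solution of $\partial_t\theta+u\cdot\nabla\theta+\kappa\Lambda^\beta\theta=g$, with $u\in L_t^\infty C_z^{1-\beta}$ and $g$ bounded, is Hölder continuous at positive times, with bounds depending only on these norms. Hence $b_m\le Cm^{-\eta}$ for some $\eta>0$. Then (7.1) gives $a_m\le C(m^{1-\alpha-\eta}+m^{2-3\alpha})$, which proves the claim.

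Finally, suppose $b_m\le Cm^{-\gamma}$ with $0\le\gamma<1$. The same frequency decomposition gives
$$
\|\Delta_m(u\cdot\nabla\theta)-S_mu\cdot\nabla\Delta_m\theta\|_\infty\le Cm^{\gamma_1-\gamma}.
$$
By the maximum principle, $b_m\le Cm^{-\gamma-(\beta-\gamma_1)}$. Starting from $\gamma=0$, we reach an exponent larger than $1$ in finitely many steps. So $\nabla\theta$ is bounded. ∎

## References

1. L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, manuscript (2026).
2. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Extending the Córdoba–Martínez-Zoroa IPM blow-up to uniformly space-time smooth forcing*, arXiv:2609.16470.
3. J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis*, arXiv:2210.07191.
4. C. Cheverry, *Cascade of phases in turbulent flows*, Bull. Soc. Math. France 134 (2006).
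5. P. Constantin, V. Vicol, *Nonlinear maximum principles for dissipative linear nonlocal operators and applications*, Geom. Funct. Anal. 22 (2012).
6. D. Córdoba, A. Laín-Sanclemente, L. Martínez-Zoroa, *Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force* (2025).
7. D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.
8. D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time blow-up for the hypodissipative Navier Stokes equations with a force in $L^1_tC_x^{1,\epsilon}\cap L^\infty_tL^2_x$*, Arch. Ration. Mech. Anal. 250 (2026), 38.
9. F. Hadadifard, A. Stefanov, *On the global regularity of the 2D critical Boussinesq system with $\alpha>2/3$*, arXiv:1610.05125.
10. T. Hmidi, S. Keraani, F. Rousset, *Global well-posedness for a Boussinesq–Navier–Stokes system with critical dissipation*, J. Differential Equations 249 (2010).
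11. T. Hmidi, S. Keraani, F. Rousset, *Global well-posedness for Euler–Boussinesq system with critical dissipation*, Comm. Partial Differential Equations 36 (2011).
12. Q. Jiu, C. Miao, J. Wu, Z. Zhang, *The two-dimensional incompressible Boussinesq equations with general critical dissipation*, SIAM J. Math. Anal. 46 (2014).
13. Q. Li, J. Wu, X. Xu, Z. Ye, *Global regularity of the two-dimensional fractional Boussinesq equations with critical dissipation*, arXiv:2611.08765.
14. L. Silvestre, *Hölder estimates for advection fractional-diffusion equations*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012).
15. A. Stefanov, J. Wu, X. Xu, Z. Ye, Math. Ann. 391 (2025), 5965–6012.
16. A. Stefanov, J. Wu, X. Xu, Z. Ye, *Global regularity of the 2D fractional Boussinesq equations with subcritical dissipation*, arXiv:2606.03680.
17. J. Wu, X. Xu, L. Xue, Z. Ye, *Regularity results for the 2D Boussinesq equations with critical or supercritical dissipation*, Commun. Math. Sci. 14 (2016), 1963–1997.
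18. Z. Ye, *Global smooth solution to the 2D Boussinesq equations with fractional dissipation*, arXiv:1510.03237.
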